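\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cited}[prop]{Theorem}

\def\co{\colon\thinspace}
\newcommand{\rmd}{\mathrm d}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\HH}{\mathcal H}
\newcommand{\fs}{\mathfrak s}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[Virtually contact three-manifolds]
{The Weinstein conjecture for virtually contact three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that every closed virtually contact $3$-manifold carries a closed
characteristic. This answers a question of Paternain in dimension three.
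If the manifold is orientable, aspherical and not a graph manifold, there are
infinitely many closed characteristics.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction\label{sec:intro}}

The Weinstein conjecture predicts a closed characteristic on every closed energy
surface of contact type. Many energy surfaces of magnetic systems are not of contact
type, often because the symplectic form is not exact on them.
Cieliebak--Frauenfelder--Paternain \cite{cfp10} observed that above the Ma\~n\'e
critical value a contact form with uniform bounds still exists on a covering, and
called such energy surfaces virtually contact. Paternain asked whether every closed
virtually contact manifold has a closed characteristic, see \cite{bwz,wz}.

In dimension $3$ the answer is positive if the manifold itself is of contact type,
by the theorem of Taubes \cite{tau07}. Otherwise the fundamental group is
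non-amenable, and the contact form lives on an open manifold and is not invariant
under deck transformations. Closed characteristics were found for energy surfaces in
twisted cotangent bundles in \cite{cfp10}. Wiegand--Zehmisch \cite{wz} constructed
further virtually contact manifolds, among them connected sums and hyperbolic mapping
tori. Bae--Wiegand--Zehmisch \cite{bwz} proved existence in dimension $3$ if the
contact form is $C^3$-bounded and the covering is overtwisted or has non-trivial
$\pi_2$. Their method produces contractible orbits, so it cannot cover all tight
structures on aspherical manifolds. We remove all of these assumptions.

\begin{thm}
\label{thm:main}
Every closed virtually contact $3$-manifold carries a closed characteristic.
\end{thm}

The lower bound on the contact form in the direction of the characteristics cannot
be omitted. The horocycle flow of a closed hyperbolic surface has no periodic orbit,
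although it is the characteristic flow of the differential of a limit of contact
forms. The corresponding question in higher dimensions contains the Weinstein
conjecture, and we do not address it.

The orbits that we add to those of \cite{bwz} are homologically non-trivial in a
finite cover. Varying the cover gives a multiplicity result, which applies in
particular to the hyperbolic examples in \cite[Section 2.6]{wz}.

\begin{thm}
\label{thm:infinite}
Let $(M,\omega)$ be a closed connected orientable virtually contact $3$-manifold
that is aspherical and not a graph manifold.
\begin{enumerate}
\item[(a)] For each $\phi\in H^1(M;\Z)$ of positive Thurston norm there is a closed
characteristic $\gamma$ with $\phi(\gamma)\neq0$. In particular, the closed
characteristics span $H_1(M;\Q)$ if $M$ is hyperbolic.
\item[(b)] There is no finite set of loops in $M$ such that each closed
characteristic is freely homotopic to a power of one of them. In particular, there
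are infinitely many non-contractible closed characteristics.
\end{enumerate}
\end{thm}

No non-degeneracy is assumed. Nor do we assume stability, as in the extension of
Taubes' theorem by Hutchings--Taubes \cite{ht09}, or that the flow is quasigeodesic,
as in Frankel's theorem \cite{fra18} for hyperbolic manifolds.

The model for our proof is an argument of Chen \cite{che00}. He considers a
hypersurface of contact type in a closed symplectic $4$-manifold with $b^+>1$ whose
canonical class is non-zero on the hypersurface. Taubes' canonical curve has to cross
the hypersurface, and stretching the neck yields closed characteristics. Two things
are missing in our situation.

The first is a bound on the Hofer energy. Without the contact type condition the
level curves in the neck can become arbitrarily long. This is the phenomenon of feral
curves discovered by Fish--Hofer \cite{fh23}. Such curves lead to closed invariant
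sets, and bounds on their topology were exploited for this purpose in
\cite{cgp24,fh23,pra24}. In Section \ref{sec:neck} we prove that in a virtually
contact neck a bound on the topology implies a bound on the length of suitable level
curves. The reason is that, apart from boundedly many places, a holomorphic curve
only sees abelian subgroups of $\pi_1M$, over which the contact form can be averaged.

The second is an ambient manifold. In Section \ref{sec:near} we start with a merely
smooth embedding of $M$ into a symplectic $4$-manifold. We turn it into an embedding
of $(M,\omega)$ into a closed near-symplectic manifold with non-zero Seiberg--Witten
invariants. Near-symplectic forms with prescribed behaviour along contact
hypersurfaces were constructed by Gay--Kirby \cite{gk04}. For an arbitrary $\omega$
we use Runge approximation and an elliptic surface instead. Gerig's extension
\cite{ger20,ger22} of Taubes' work then provides holomorphic curves. The smooth
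embeddings are constructed in Section \ref{sec:hosts} for finite covers of $M$, using
geometrization and virtual fibring.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Holomorphic curves in a virtually contact neck\label{sec:neck}}

\subsection{Definitions\label{subsec:def}}

Let $M$ be a closed connected $3$-manifold with a Riemannian metric $g$, and let
$\omega$ be a closed $2$-form on $M$ without zeros. A {\bf closed characteristic} is
a compact leaf of the line field $\ker\omega$. We use the same symbol for a tensor on
$M$ and for its lifts. Following \cite{cfp10,wz}, the pair $(M,\omega)$ is
{\bf virtually contact} if on some covering $M'$ there is a $1$-form $\alpha$ with
$\rmd\alpha=\omega$ such that, for a constant $c>0$,
\[
\sup_{M'}|\alpha|<\infty
\qquad\text{and}\qquad
|\alpha(v)|\geq c|v|\quad\text{for all }v\in\ker\omega\,.
\]
Such an $\alpha$ is a contact form. The virtually contact manifold is
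{\bf non-trivial} if no primitive of $\omega$ on $M$ is a contact form.

We can always take $M'$ to be the universal cover $\widetilde M$. Hence finite covers
of $(M,\omega)$ are virtually contact. Their closed characteristics cover closed
characteristics of $M$. So we assume from now on that $M$ is orientable. Then
$\ker\omega$ is spanned by a unit vector field $V$, which we choose such that
$\alpha(V)\geq c$. Set $\lambda=g(V,\,.\,)$ and orient $M$ by $\lambda\wedge\omega$.
We write $e_\omega\in H^2(M;\R)$ for the real Euler class of
$\ker\lambda\cong TM/\ker\omega$, oriented by $\omega$.

\subsection{Amenable subgroups\label{subsec:amenable}}

Averaging over an amenable group is familiar in this context, cf.\ \cite{cfp10}. We
need it for subgroups and with uniform constants. The lemma also shows that the
$C^3$-bound required in \cite{bwz} can always be achieved.

\begin{lem}
\label{lem:average}
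There are positive constants $c_0,C_0,C_1,\ldots$ with the following property. For
every amenable subgroup $G\subset\pi_1M$ the form $\omega$ has a primitive $\alpha_G$
on $\widetilde M/G$ such that $\alpha_G(V)\geq c_0$ and $|\nabla^k\alpha_G|\leq C_k$
for all $k\geq0$.
\end{lem}

\begin{proof}
We begin with the trivial subgroup. Cover $M$ by the interiors of finitely many
closed coordinate cubes in which $V=\partial_{x_1}$. Choose a subordinate partition
of unity and a primitive of $\omega$ on each cube. Lifting to $\widetilde M$ gives
cubes $B_\nu$, functions $\chi_\nu$ and $1$-forms $\beta_\nu$. On $B_\nu$ write
$\alpha=\beta_\nu+\rmd f_\nu$. The functions $f_\nu$ have a common Lipschitz
constant. Let $f_\nu^\delta$ be the convolution of $f_\nu$ with a non-negative
mollifier of small radius $\delta$, defined near the support of $\chi_\nu$. Set
\[
\alpha'=\alpha+\rmd\sum_\nu\chi_\nu(f_\nu^\delta-f_\nu)
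=\sum_\nu\chi_\nu(\beta_\nu+\rmd f_\nu^\delta)
+\sum_\nu(f_\nu^\delta-f_\nu)\,\rmd\chi_\nu\,.
\]
The last sum is $O(\delta)$ uniformly. Since convolution commutes with
$\partial_{x_1}$, we have $(\beta_\nu+\rmd f_\nu^\delta)(V)\geq c-O(\delta)$. Fix
$\delta$ such that $\alpha'(V)\geq c_0:=c/2$.

Let $x$ be an interior point of $B_\mu$ and normalize $f_\mu(x)=0$. Near $x$ we have
\[
\alpha'=\beta_\mu+\rmd\sum_\nu\chi_\nu h_\nu\,,\qquad
h_\nu=f_\nu^\delta-f_\nu+f_\mu\,.
\]
Here $h_\nu(x)=O(\delta)$, and $\rmd h_\nu=\rmd f_\nu^\delta+\beta_\nu-\beta_\mu$ is
bounded with all derivatives, independently of $\mu$ and $\nu$. This gives bounds
$|\nabla^k\alpha'|\leq C_k$.

The primitives of $\omega$ on $\widetilde M$ that satisfy all these bounds form a
non-empty convex set. It is compact in the $C^\infty_{\mathrm{loc}}$-topology, and
$\pi_1M$ acts on it by affine homeomorphisms. An amenable subgroup has a fixed point.
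\end{proof}

\subsection{Stretching the neck\label{subsec:stretch}}

On $N_\varepsilon=[-\varepsilon,\varepsilon]\times M$ consider
\[
\Omega_M=\omega+\rmd(t\lambda)=\rmd t\wedge\lambda+\omega_t\,,\qquad
\omega_t=\omega+t\,\rmd\lambda\,.
\]
For small $t$ we have $\lambda\wedge\omega_t>0$, so that $\Omega_M$ is symplectic.
Let $V_t$ be the unit vector field in $\ker\omega_t$ with $\lambda(V_t)>0$. We fix
$\varepsilon>0$ and $c_1>0$ such that for $|t|\leq5\varepsilon$ this makes sense, and
$\theta(V_t)\geq2c_1$ holds for $\theta=\lambda$ and for all the forms
$\theta=\alpha_G+t\lambda$. These forms are uniformly bounded. Hence there is a
constant $C$ such that each of them satisfies
\begin{equation}
\label{eq:theta}
c_1-C|v-V_t|^2\leq\theta(v)\leq C\qquad\text{for all unit vectors }v\,.
\end{equation}

Choose an $\omega$-compatible complex structure $j$ on $\ker\lambda$. For $n\in\N$ we
use the coordinate $s=nt$ and the metric $\rmd s^2+g$ on $N_\varepsilon$. Define an
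$\Omega_M$-compatible almost complex structure by $J_n\partial_s=V_t$ and
$J_n|_{\ker\lambda}=j$. For $v=aV_t+b\,\partial_s+w$ with $w\in\ker\lambda$ we have
\begin{equation}
\label{eq:Jn}
\begin{aligned}
\Omega_M(v,J_nv)&=\tfrac1n\lambda(V_t)(a^2+b^2)+\omega_t(w,jw)\,,\\
(\rmd s\wedge\lambda)(v,J_nv)&=\lambda(V_t)(a^2+b^2)\,.
\end{aligned}
\end{equation}
An almost complex structure $J$ on $N_\varepsilon$ is called {\bf $n$-stretched} if
\[
\Omega_M(v,Jv)\geq\tfrac12\Omega_M(v,J_nv)
\qquad\text{and}\qquad
|Jv-J_nv|\leq\delta_1|v|
\]
for all $v$. This holds in a $C^0$-neighbourhood of $J_n$. By \eqref{eq:Jn} we can fix
$\delta_1\in(0,1/2)$ and $c_2>0$, independently of $n$, such that all $n$-stretched
$J$ satisfy
\begin{equation}
\label{eq:tame}
(\rmd s\wedge\lambda+\Omega_M)(v,Jv)\geq c_2|v|^2\,.
\end{equation}

For an orientable surface $S$ of finite type let $\chi_-(S)$ be the sum of
$\max(0,-\chi)$ over its components. If $S$ is transverse to a level of $s$, we regard
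the intersection as a $1$-manifold $\Gamma_s\subset M$ and call $s$ {\bf regular}.
The aim of this section is the following statement.

\begin{prop}
\label{prop:neck}
Let $(M,\omega)$ be virtually contact, and let $\phi$ be a homomorphism from
$H_1(M;\Z)$ to an abelian group. Suppose that $N_\varepsilon$ lies in a $4$-manifold
that contains, for each $n\in\N$, a properly embedded oriented surface $S_n$ of finite
type without boundary such that:
\begin{enumerate}
\item[(i)] $S_n\cap N_\varepsilon$ is holomorphic for an $n$-stretched almost complex
structure;
\item[(ii)] $\int_{S_n\cap N_\varepsilon}\Omega_M$ and $\chi_-(S_n)$ are bounded
independently of $n$;
\item[(iii)] each regular level $\Gamma_s$ of $S_n$ has a component on which $\phi$
is non-zero.
\end{enumerate}
Then there is a closed characteristic $\gamma$ with $\phi(\gamma)\neq0$.
\end{prop}

\subsection{Level curves\label{subsec:level}}

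We write $S=S_n$ and denote by $C$ various constants that do not depend on $n$. Orient
$\Gamma_s$ as the boundary of the part of $S$ below it. Its unit tangent vector $v$
then satisfies $\rmd s(-Jv)>0$. With respect to arc length set
\[
\ell(s)=\int_{\Gamma_s}1\,,\qquad q(s)=\int_{\Gamma_s}|v-V_{s/n}|^2\,.
\]
For regular $s<s'$ let $S[s,s']$ be the part of $S$ between the two levels. The
interval $[s,s']$ is called {\bf abelian} if for each component $F$ of $S[s,s']$ the
image of $\pi_1F$ in $\pi_1M$ is abelian.

\begin{lem}
\label{lem:levels}
We have
\begin{equation}
\label{eq:integral}
\int_{-n\varepsilon}^{n\varepsilon}\Big(\frac{\ell(s)}n+q(s)\Big)\rmd s\leq C\,.
\end{equation}
If $s<s'$ are regular, and either $s'-s\leq2$ or $[s,s']$ is abelian, then
\begin{equation}
\label{eq:step}
\ell(s')\leq C\big(\ell(s)+q(s')+1\big)\,.
\end{equation}
\end{lem}

\begin{proof}
Write the unit tangent vector as $v=aV_t+w$. Then $a=\rmd s(-J_nv)>-\delta_1$. If
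$a\geq0$, the triangle inequality gives $|a-1|\leq|w|$. If $a<0$, it gives
$|w|\geq1/2$. In both cases $|v-V_t|\leq4|w|$. With \eqref{eq:Jn} and
$0<\rmd s(-Jv)\leq C$ we obtain
\[
\frac1n+|v-V_t|^2\leq C\,\frac{\Omega_M(-Jv,v)}{\rmd s(-Jv)}\,.
\]
By the co-area formula the integral of the last quotient over all regular levels is at
most $\int_{S\cap N_\varepsilon}\Omega_M$. This proves \eqref{eq:integral}.

The case $s'-s\leq2$ of \eqref{eq:step} is a version of the exponential area bound of
\cite{fh23}. Put $\Lambda(s)=\int_{\Gamma_s}\lambda$. By \eqref{eq:tame} we have
$|\rmd\lambda|\leq C(\rmd s\wedge\lambda+\Omega_M)$ on $S$. So for all regular $s'>s$
\[
\Lambda(s')=\Lambda(s)+\int_{S[s,s']}\rmd\lambda
\leq\ell(s)+C+C\int_s^{s'}\Lambda\,.
\]
Gronwall's inequality gives $\Lambda(s')\leq C(\ell(s)+1)$ for $s'-s\leq2$. On the
other hand, $\Lambda(s')\geq c_1\ell(s')-Cq(s')$ by \eqref{eq:theta}.

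Now let $[s,s']$ be abelian. A component $F$ of $S[s,s']$ lifts to
$[-\varepsilon,\varepsilon]\times\widetilde M/G$ for an abelian subgroup $G$. There
$\Omega_M$ has the primitive $\alpha_G+t\lambda$. Apply Stokes' theorem to each $F$
with its own primitive, estimate the boundary terms by \eqref{eq:theta}, and take the
sum. The result is
\[
c_1\ell(s')-Cq(s')\leq C\ell(s)+\int_{S[s,s']}\Omega_M\,.\qedhere
\]
\end{proof}

By \eqref{eq:integral} there are regular values
$s_-\in(-n\varepsilon,-n\varepsilon/2)$ and $s_+\in(n\varepsilon/2,n\varepsilon)$ with
$\ell(s_\pm)\leq C$.

\begin{lem}
\label{lem:count}
A family of non-abelian intervals in $[s_-,s_+]$ with pairwise disjoint interiors has
at most $C$ members.
\end{lem}

\begin{proof}
Let $S'$ be obtained from $S[s_-,s_+]$ by attaching a disc to each boundary circle
that is contractible in $M$. The projection to $M$ extends continuously to $S'$.
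Non-contractible loops in $M$ have length bounded away from zero, so $S'$ has at most
$C$ boundary circles. The genera of disjoint subsurfaces of a connected surface add up
to at most its genus. It follows that $\chi_-(S')\leq\chi_-(S)+C\leq C$.

Given $m$ non-abelian intervals with disjoint interiors, choose over each of them a
component with non-abelian image in $\pi_1M$. After removing thin collars we have
pairwise disjoint compact connected surfaces $F_1,\ldots,F_m$ in the interior of
$S'$. Each complementary region that is a disc is adjacent to at most one $F_i$, and
we add it to that $F_i$. The enlarged $F_i$ still have non-abelian fundamental group,
so $\chi(F_i)\leq-1$. In a component of $S'$ that contains some $F_i$, all remaining
complementary regions have $\chi\leq0$. Hence $m\leq\chi_-(S')$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:neck}\label{subsec:pfneck}}

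Put $s_0=s_-$. For each integer $1\leq k\leq s_+-s_-$ choose a regular value
$s_k\in(s_-+k-1,s_-+k)$ at which $q$ does not exceed its mean over this interval. Then
$s_k-s_{k-1}\leq2$, and $\sum_{k\geq1}q(s_k)\leq C$ by \eqref{eq:integral}.

Let $k_0=0$, and let $k_{i+1}$ be the least $k>k_i$ for which $[s_{k_i},s_k]$ is not
abelian, as long as there is one. By Lemma \ref{lem:count} this stops after at most
$C$ steps. Every $s_k$ can therefore be reached from $s_0$ through a bounded number of
intervals with end points among the chosen values, each of which is abelian or of
length at most $2$. Applying \eqref{eq:step} to each of them we get
\[
\ell(s_k)\leq C\qquad\text{for all }k\,.
\]

For large $n$ at least $\sqrt n-2$ of the $s_k$ lie in $[0,\sqrt n]$. One of these
satisfies $q(s_k)\leq C/\sqrt n$. Put $t_n=s_k/n$, and let $\gamma_n$ be a component
of $\Gamma_{s_k}$ with $\phi(\gamma_n)\neq0$, parametrized by arc length. The lengths
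of the $\gamma_n$ are bounded from above. They are bounded away from zero because
$\gamma_n$ is not contractible. Moreover,
\[
t_n\longrightarrow0\qquad\text{and}\qquad
\int|\dot\gamma_n-V_{t_n}(\gamma_n)|^2\longrightarrow0\,.
\]
By the Arzel\`a--Ascoli theorem a subsequence converges uniformly to a periodic orbit
of $V$ of positive period. This orbit is homotopic to $\gamma_n$ for large $n$ in the
subsequence. So $\phi$ is non-zero on the underlying closed characteristic.
\hfill Q.E.D.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{A near-symplectic embedding\label{sec:near}}

\subsection{Hosts\label{subsec:hostdef}}

A {\bf host} for $M$ consists of a closed connected symplectic $4$-manifold $Y$, a
symplectic torus $T\subset Y$ of self-intersection zero, and a smooth embedding
$M\subset Y\setminus T$. No relation between $\omega$ and the symplectic form of $Y$
is required. Let
\[
\kappa\in H_1(M;\Z)
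\]
be the Poincar\'e dual of $c_1(Y)|_M$. We say that a class in $H^2(M;\R)$
{\bf extends} if it is the restriction of a class in $H^2(Y;\R)$ that vanishes on $T$.

\begin{prop}
\label{prop:host}
Let $(M,\omega)$ be virtually contact and let $(Y,T)$ be a host for which $[\omega]$
and $e_\omega$ extend. If $\phi$ is a homomorphism from $H_1(M;\Z)$ to an abelian
group with $\phi(\kappa)\neq0$, then there is a closed characteristic $\gamma$ with
$\phi(\gamma)\neq0$.
\end{prop}

The proof occupies this section. Recall that a closed $2$-form $\Omega$ on an oriented
$4$-manifold is {\bf near-symplectic} if at each point either $\Omega^2>0$, or
$\Omega=0$ and $\nabla\Omega$ has rank $3$. This holds where $\Omega$ is self-dual and
transverse to the zero section of $\Lambda^+$.

\subsection{Runge approximation\label{subsec:runge}}

Remove from $Y\setminus(M\cup T)$ two small balls, one on each side of $M$, and glue
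in $[0,1]\times S^3$ to obtain $Y\#(S^1\times S^3)$. In this manifold $M$ is
non-separating. Set
\[
W=\big(Y\#(S^1\times S^3)\big)\setminus T\,.
\]
Identify a tubular neighbourhood of $M$ with $N_{5\varepsilon}$ such that
$\Omega_M^2>0$. Let $\T=\C/\Z[i]$, with coordinate $\zeta$. Identify a closed tubular
neighbourhood of $T$, disjoint from $N_{5\varepsilon}$, with
$\{1\leq|w|\leq\infty\}\times\T$. Here $T=\{w=\infty\}$, and the complex orientations
of $T$ and of its neighbourhood are to agree with the symplectic ones.

Choose a metric on $W$ for which $\Omega_M$ is self-dual on $N_{5\varepsilon}$ and
which equals $|\rmd w/w|^2+|\rmd\zeta|^2$ on $\{|w|\geq1\}$. Then $W$ has a flat
cylindrical end $[0,\infty)\times T^3$ with coordinate $r=\log|w|$. Extend $r$ to a
smooth function that is negative elsewhere. Consider the elliptic operator
\[
D=(\rmd^*,\sqrt2\,\rmd^-)\co\Omega^1(W)\longrightarrow\Omega^0(W)\oplus\Omega^-(W)\,.
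\]
If $Da=0$, then $\rmd a$ is self-dual.

Let $L^2_{k,\delta}$ be the space of sections $a$ with $e^{-\delta r}a\in L^2_k$. By
\cite{lm85}, for $\delta$ outside a discrete set the operators
\[
D\co L^2_{1,\delta}\to L^2_{0,\delta}
\qquad\text{and}\qquad
D^*\co L^2_{1,-\delta}\to L^2_{0,-\delta}
\]
are Fredholm, and the image of each is the annihilator of the kernel of the other. We
only use such $\delta$.

The operator $DD^*$ is the Hodge Laplacian. So solutions of $D^*v=0$ have the unique
continuation property \cite{aro57}. On the end their components in a parallel frame
are harmonic functions. Fourier expansion along $T^3$ shows that a solution on
$\{r\geq r_0\}$ that lies in $L^2_{0,-\delta}$ for all $\delta$ is zero. The
finite-dimensional kernels of $D^*$ decrease as $\delta$ increases, and we have just
seen that their intersection is trivial. Hence there is $\delta_0>0$ such that $D^*$
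is injective and $D$ is surjective for $\delta\geq\delta_0$.

Let $\HH$ be the space of solutions of $Dh=0$ on $W$ that lie in $L^2_{1,\delta}$ for
some $\delta$. The next lemma adapts the duality argument of Lax \cite{lax56} and
Malgrange \cite{mal56}.

\begin{lem}
\label{lem:runge}
\begin{enumerate}
\item[(a)] If $Da=0$ near $N_{4\varepsilon}$, then $a$ can be approximated in
$L^2(N_{4\varepsilon})$ by elements of $\HH$.
\item[(b)] For each $x\in W$ the map $\HH\to\Lambda_x^+$, $h\mapsto\rmd h(x)$, is
surjective.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K\subset W$ be compact with connected complement, and let $b$ be a distributional
$1$-form that is supported in $K$ and annihilates $\HH$. We claim that $b=D^*v$ for a
distribution $v$ supported in $K$.

Using a properly supported parametrix write $b=D^*v_1+b_1$, where $v_1$ and $b_1$ have
compact support and $b_1$ is smooth. Then $b_1$ annihilates $\HH$. So for each
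$\delta\geq\delta_0$ we can solve $D^*v_2=b_1$ in $L^2_{1,-\delta}$. By injectivity
$v_2$ is independent of $\delta$, and so it vanishes for large $r$. The sum
$v=v_1+v_2$ solves $D^*v=0$ on the connected set $W\setminus K$. By unique
continuation it vanishes there. This proves the claim.

For (a) let $b\in L^2(N_{4\varepsilon})$ be orthogonal to the restrictions of all
elements of $\HH$. The claim applies because $M$ is non-separating. It gives
$\langle b,a\rangle=\langle v,Da\rangle=0$, as required.

If (b) fails, there is $0\neq\vartheta\in\Lambda_x^+$ such that the distribution
$b(a)=\langle\rmd a(x),\vartheta\rangle$ annihilates $\HH$. Then $b=D^*v$ with $v$
supported at $x$. By ellipticity $D^*$ raises the order of such a distribution by
exactly one, so $v$ has order zero. Thus $\langle\rmd a(x),\vartheta\rangle$ is a
linear function of $Da(x)$. This is absurd, since there is a $1$-form $a$ with
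$\rmd^*a(x)=0$ and $\rmd a(x)=\vartheta$.
\end{proof}

\subsection{Prescribing the neck\label{subsec:prescribe}}

\begin{lem}
\label{lem:open}
If $[\omega]$ extends, then $W$ carries a near-symplectic form that equals $\Omega_M$
on $N_{2\varepsilon}$ and, for large $r$, a positive constant multiple of
$\re\big(\rmd(w^k)\wedge\rmd\zeta\big)$ for some $k\geq1$.
\end{lem}

\begin{proof}
By assumption there is a closed $2$-form $\sigma$ on $W$ that equals $\Omega_M$ on
$N_{5\varepsilon}$ and vanishes on the end. Solve $Da_0=(0,-\sqrt2\,\sigma^-)$ in
$L^2_{1,\delta_0}$. Then $\sigma+\rmd a_0$ is self-dual, and $Da_0=0$ on
$N_{5\varepsilon}$. By Lemma \ref{lem:runge}(a) and interior estimates there is
$h\in\HH$ such that $a_0-h$ is as $C^1$-small on $N_{3\varepsilon}$ as we wish. Choose
$\delta\geq\delta_0$ with $h\in L^2_{1,\delta}$, and an integer $k>\delta$.

On the end the form $\re(w^k\rmd\zeta)$ lies in the kernel of $D$. Cut it off and
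correct the compactly supported error by an element of $L^2_{1,\delta_0}$. This gives
$h_k\in\HH$. For small $\mu>0$ the form
\[
a=a_0-h+\mu h_k
\]
is still $C^1$-small on $N_{3\varepsilon}$, and $\sigma+\rmd a$ is self-dual. On the
end we have $a=\mu\re(w^k\rmd\zeta)+a'$, and interior estimates give
$|a'|+|\nabla a'|=O(e^{\delta r})$. In contrast, the norm of the self-dual form
$\re\big(\rmd(w^k)\wedge\rmd\zeta\big)$ is a positive multiple of $e^{kr}$.

Multiply $a$ by a cut-off function, fixed in advance, that is $0$ on
$N_{2\varepsilon}$ and $1$ outside $N_{3\varepsilon}$. For large $r_0$ cut off $a'$ in
$\{r_0\leq r\leq r_0+1\}$. This changes $\sigma+\rmd a$ into a closed form $\Omega'$
with the required values on $N_{2\varepsilon}$ and for large $r$. It has positive
square on $N_{3\varepsilon}\cup\{r\geq r_0\}$ and is self-dual on the complement $U$
of this set.

Let $K\subset U$ be a compact neighbourhood of the zero set of $\Omega'$. By Lemma
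\ref{lem:runge}(b) a finite-dimensional subspace $\HH_0\subset\HH$ surjects onto
$\Lambda_x^+$ for all $x\in K$. Let $\chi$ have compact support in $U$ and equal $1$
near $K$. For small $h'\in\HH_0$ the form $\Omega'+\rmd(\chi h')$ is self-dual on $K$
and has positive square outside the interior of $K$. By Sard's theorem it vanishes
transversely for almost all such $h'$.
\end{proof}

\subsection{An elliptic cap\label{subsec:cap}}

\begin{prop}
\label{prop:embed}
Let $(Y,T)$ be a host for which $[\omega]$ extends. Then there is a closed symplectic
manifold $X_0$ with $b^+>1$, obtained from $Y$ by a symplectic sum along $T$, such that
$X=X_0\#(S^1\times S^3)$ carries a near-symplectic form $\Omega$ that equals
$\Omega_M$ on $N_{2\varepsilon}$. The zero set of $\Omega$ is a single untwisted
circle.
\end{prop}

A zero circle is {\bf untwisted}, or even, if the natural splitting of its normal
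bundle into a line bundle and a plane bundle is trivial, see \cite{per06}.

\begin{proof}
Take $k$ from Lemma \ref{lem:open}. Let $\Sigma$ be the compact hyperelliptic curve
$y^2=1-z^{2k+2}$ of genus $k$. The holomorphic form $z^{k-1}\rmd z/y$ has order $k-1$
at the two points over $z=0$ and no other zeros. Let $E$ be the minimal resolution of
the quotient of $\Sigma\times\T$ by $(z,y,\zeta)\mapsto(z,-y,-\zeta)$. This is a
projective surface. The singularities of the quotient are ordinary double points,
whose resolution is crepant. So $z^{k-1}y^{-1}\rmd z\wedge\rmd\zeta$ induces a
holomorphic $2$-form $\Theta$ on $E$ that has no zeros outside the torus
$T_E=\{z=0\}$. In particular, $\re\Theta$ is symplectic on $E\setminus T_E$. After a
holomorphic change of the coordinate $z$, a neighbourhood of $T_E$ is
$\{|u|<2u_0\}\times\T$ with
\[
\Theta=\rmd(u^k)\wedge\rmd\zeta\,.
\]

For large $\nu>0$ glue $W\setminus\{|w|\geq2\nu u_0\}$ to $E\setminus\{|u|\leq u_0\}$
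by $w=\nu u$. The form from Lemma \ref{lem:open} matches a positive multiple of
$\re\Theta$. We obtain a closed near-symplectic manifold $(X,\Omega)$.

Since $1/w$ and $u$ are normal coordinates for $T$ and $T_E$, we have
$X=X_0\#(S^1\times S^3)$, where $X_0$ is the fibre sum of $Y$ and $E$ along these
tori. Scale a K\"ahler form on $E$ so that the tori have equal area. By Gompf
\cite[Theorem 1.4]{gom95} the manifold $X_0$ has a symplectic form that agrees with
that of $Y$ outside a small neighbourhood of $T$. This form is unrelated to $\Omega$.
The classes of the real and imaginary parts of $\Theta$ vanish on $T_E$ and span a
positive definite plane. Hence $b^+(X_0)\geq2$.

Finally we use two results of Perutz \cite[Theorems 1.4 and 1.8]{per06}. On a
connected near-symplectic manifold, a number $m\geq2$ of zero circles can be reduced
to $m-1$ by a modification in a ball. On a closed one, the number of untwisted circles
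has the parity of $1-b_1+b^+$. This quantity is even for the almost complex manifold
$X_0$, and hence odd for $X$. So the zero set is not empty. Working in the connected
manifold $X\setminus N_{2\varepsilon}$ we reduce it to one circle, which must be
untwisted.
\end{proof}

\subsection{Holomorphic curves\label{subsec:curves}}

Let $Z$ be the zero circle. After a deformation supported near $Z$ we assume that
$\Omega$ is in Honda's normal form there \cite{hon04}. On $X\setminus Z$ the form
$\Omega$ determines a spin$^c$ structure $\fs_\Omega$. We need the following case of
Gerig's theorem that near-symplectic Gromov invariants and Seiberg--Witten invariants
agree modulo $2$. See \cite[Sections 1.3 and 1.4]{ger22} for the existence statement
and \cite[Proposition 3.16]{ger20} for (ii) and (iii).

\begin{cited}[Gerig]
\label{thm:gerig}
Let $(X,\Omega)$ be a closed connected near-symplectic manifold with $b^+>1$ and one
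untwisted zero circle $Z$ in normal form. Let $\fs$ be a spin$^c$ structure with
$1$-dimensional Seiberg--Witten moduli space whose invariant is odd on some class in
$H_1(X;\Z)$. Assume that $c_1(\fs)$ evaluates to $\pm1$ on each embedded sphere of
self-intersection $-1$.

Then $Z$ has an arbitrarily small open tubular neighbourhood whose complement
$X^\circ$ has concave contact boundary $(S^1\times S^2,\lambda_Z)$, with $\lambda_Z$
non-degenerate, such that the following holds. For generic admissible $J$ on
\[
\widehat X=\big((-\infty,0]\times S^1\times S^2\big)\cup X^\circ
\]
there is a finite sum $\CC=\sum m_i\Sigma_i$, $m_i\geq1$, of connected $J$-holomorphic
curves of finite type, closed or asymptotic to Reeb orbits, such that:
\begin{enumerate}
\item[(i)] the class of $\CC$ in $H_2(X^\circ,\partial X^\circ;\Z)$ is Poincar\'e dual
to $\fs-\fs_\Omega$;
\item[(ii)] the $\Sigma_i$ are embedded, pairwise disjoint, and of Fredholm index $0$
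or $1$;
\item[(iii)] $m_i=1$ unless $\Sigma_i$ is a torus or a plane.
\end{enumerate}
\end{cited}

Here {\bf admissible} means that $J$ is $\Omega$-compatible on $X^\circ$ and equals a
translation invariant structure $J_Z$ on the end. Writing $r$ now for the coordinate
on $(-\infty,0]$, the structure $J_Z$ maps $\partial_r$ to the Reeb field $R$ and
restricts to a $\rmd\lambda_Z$-compatible structure on $\ker\lambda_Z$. We fix a
suitable $J_Z$; the generic extensions are dense. Gerig's hypothesis on spheres is
that the class in (i) has intersection number at least $-1$ with each symplectic
$(-1)$-sphere. This follows from ours because
$c_1(\fs)=c_1(\fs_\Omega)+2(\fs-\fs_\Omega)$.

Let $\fs_+$ and $\fs_-$ be the spin$^c$ structures on $X$ induced by the canonical
spin$^c$ structure of the symplectic manifold $X_0$ and by its conjugate.

\begin{lem}
\label{lem:sw}
Theorem \ref{thm:gerig} applies to $\fs_+$ and to $\fs_-$.
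\end{lem}

\begin{proof}
On $X_0$ both structures have moduli spaces of dimension zero and invariant $\pm1$, by
Taubes \cite{tau94}. By Ozsv\'ath--Szab\'o \cite[Proposition 2.2]{os00} the moduli
spaces on $X$ have dimension one, and the invariants take the value $\pm1$ on the
circle $S^1\times\{*\}$.

An embedded $(-1)$-sphere in $X$ can be moved off this circle. Surgery on the circle
makes it a $(-1)$-sphere in $X_0$, on which $c_1(X_0)$ takes an odd value. If this
value were not $\pm1$, the blow-up formula \cite{fs95} would give a basic class of
$X_0$ with moduli space of positive dimension. But symplectic manifolds with $b^+>1$
have simple type \cite{tau96}.
\end{proof}

\subsection{Bounded topology\label{subsec:topology}}

Fix $\fs\in\{\fs_+,\fs_-\}$, and choose $X^\circ$ such that its interior contains
$N_{2\varepsilon}$. Fix an admissible $J_*$. We consider generic admissible $J$ that
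lie in a fixed small $C^0$-neighbourhood of $J_*$ outside $N_{2\varepsilon}$ and are
arbitrary inside. The relative class in Theorem \ref{thm:gerig}(i) does not determine
the Chern number of $\CC$, so the following bound needs an argument.

\begin{lem}
\label{lem:topology}
If $e_\omega$ extends, then $\int_{\CC\cap X^\circ}\Omega$ and
$\chi_-\big(\bigcup\Sigma_i\big)$ are bounded independently of $J$.
\end{lem}

\begin{proof}
Integrals over $\CC$ are taken with multiplicities. Let $\CC_-$ be the part of $\CC$
in the end, and let $A$ be the total action of its asymptotic orbits.

{\it Energy.} Extend $\Omega$ over the end by $\rmd(\psi(r)\lambda_Z)$, where
$\psi=e^r$ near $0$ and $\psi=0$ for $r\leq-1$. This form is closed and has compact
support, so its integral $\rho$ over $\CC$ does not depend on $J$. By Stokes' theorem
\begin{equation}
\label{eq:energy}
\int_{\CC\cap X^\circ}\Omega+\int_{\CC_-}\rmd\lambda_Z+A=\rho\,.
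\end{equation}
All three terms are non-negative, so each is at most $\rho$. Likewise the integral of
$\lambda_Z$ over a regular level of $\CC_-$ is at most $\rho$. There are only finitely
many Reeb orbits of action at most $\rho$. Let $U\subset S^1\times S^2$ be an open
tubular neighbourhood of their union.

{\it Area away from the orbits.} There is $c_3>0$ such that
\begin{equation}
\label{eq:loop}
\int_0^a|\dot\gamma-R(\gamma)|^2\geq c_3a
\end{equation}
for all loops $\gamma\co\R/a\Z\to S^1\times S^2$ with $\lambda_Z(\dot\gamma)=1$ and
$a\leq\rho$ that are not contained in $U$. Otherwise there is a sequence of such loops
along which the mean of $|\dot\gamma-R|^2$ tends to zero and the periods converge. If
the limit period is positive, a subsequence converges uniformly to a Reeb orbit of
action at most $\rho$ that is not contained in $U$. If it is zero, a subsequence
shrinks to a point $x$. In a chart the mean of $\dot\gamma$, which is zero, then
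converges to $R(x)$. Both cases are impossible.

Use the norm defined by $\rmd\lambda_Z$ and $J_Z$ on $\ker\lambda_Z$, and parametrize
the regular level curves $\gamma$ of $\CC_-$ by $\lambda_Z(\dot\gamma)=1$. Along these
curves $\rmd\lambda_Z=|\dot\gamma-R|^2\,\rmd r\wedge\lambda_Z$ on $\CC_-$. So
\eqref{eq:energy} and \eqref{eq:loop} show that the integral of
$\rmd r\wedge\lambda_Z$ over the part of $\CC_-$ outside $(-\infty,0]\times U$ is at
most $\rho/c_3$. The area of this part in the cylindrical metric is therefore at most
$\rho/c_3+\rho$.

{\it Chern number.} Trivialize $\ker\lambda_Z$ near $\overline U$ and call the
trivialization $\tau$. On the end, the determinant line bundle of $(T\widehat X,J_*)$
is the pull back of $\ker\lambda_Z$. Choose a unitary connection on the determinant
line bundle that, on the end, is pulled back from $S^1\times S^2$ and makes $\tau$
parallel over $U$. Let $\beta$ be its Chern form. Since $J$ and $J_*$ are homotopic
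relative to the end, the relative Chern number is $c_\tau(\CC)=\int_\CC\beta$.

On $N_{2\varepsilon}$ the form $\beta$ represents $e_\omega$. Since $e_\omega$
extends, it is the restriction of a class on $X$. A neighbourhood of $Z$ has no second
cohomology. So there is a closed $2$-form $\beta'$ with compact support in the
interior of $X^\circ$ that equals $\beta$ on $N_{2\varepsilon}$. Then
\[
c_\tau(\CC)=\int_\CC\beta'
+\int_{\CC\cap(X^\circ\setminus N_{2\varepsilon})}(\beta-\beta')
+\int_{\CC_-}\beta\,.
\]
The first term depends only on the relative homology class. The second is bounded by
\eqref{eq:energy}, as $J$ is close to $J_*$ in this region. The third is bounded by
the area estimate, as $\beta$ vanishes over $U$. Hence $c_\tau(\CC)$ is bounded.

{\it Euler characteristic.} The index formula \cite[Section 3.2]{hut14} reads
\[
\ind\Sigma_i=-\chi(\Sigma_i)+2c_\tau(\Sigma_i)-\sum\mathrm{CZ}_\tau\,,
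\]
where the sum runs over the ends of $\Sigma_i$. Since $A\leq\rho$, the number of ends
of $\CC$, counted with multiplicity, and their Conley--Zehnder indices are bounded.
Closed components have even index, hence index zero. It follows that
$\sum m_i\chi(\Sigma_i)$ is bounded.

It remains to bound the positive terms of this sum. The number of planes, counted with
multiplicity, is at most the number of ends. An embedded sphere of index zero has
self-intersection $-1$. The spheres in $\CC$ are pairwise disjoint and have
multiplicity one, so there are at most $b_2(X)$ of them.
\end{proof}

\subsection{Proof of Proposition \ref{prop:host}\label{subsec:pfhost}}

Let $\kappa_\pm\in H_1(M;\Z)$ be Poincar\'e dual to $(\fs_\pm-\fs_\Omega)|_M$. The
difference of a spin$^c$ structure and its conjugate is its first Chern class, and
$c_1(X_0)|_M=c_1(Y)|_M$. So $\kappa_+-\kappa_-=\kappa$. Choose the sign such that
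$\phi(\kappa_\pm)\neq0$, and put $\fs=\fs_\pm$.

For each $n$ extend $J_n$ from $N_\varepsilon$ to an admissible structure that equals
$J_*$ outside $N_{2\varepsilon}$. A sufficiently small generic perturbation is
$n$-stretched on $N_\varepsilon$ and is covered by Lemma \ref{lem:topology}. Let $S_n$
be the union of the curves given by Theorem \ref{thm:gerig}. Then (i) and (ii) of
Proposition \ref{prop:neck} hold. Each regular level, weighted with the multiplicities
$m_i$, represents $\kappa_\pm$ up to sign. So (iii) holds as well, and Proposition
\ref{prop:neck} gives the closed characteristic.
\hfill Q.E.D.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Hosts for aspherical manifolds\label{sec:hosts}}

We use the geometrization theorem and refer to \cite{afw15} for background. A closed
orientable aspherical $3$-manifold is irreducible. It is a {\bf graph manifold} if its
geometric decomposition has no hyperbolic piece.

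\subsection{Fibred manifolds\label{subsec:fibred}}

\begin{lem}
\label{lem:fibred}
Let $p\co M\to S^1$ be a fibration with connected fibre $F$ of positive genus. Then
$M$ has a host for which every class in $H^2(M;\R)$ extends and $\kappa$ is dual to
the Euler class of $\ker Tp$.
\end{lem}

\begin{proof}
Let $B$ be a closed surface of genus $2$. Choose a smooth map $B\to S^1$ that is a
diffeomorphism on an embedded circle and is constant on a one-holed torus $B_0$
disjoint from this circle. Let $Y\subset M\times B$ be the pull back of $p$. The part
of $Y$ over the circle is a copy of $M$, and the projection $Y\to M$ is a retraction
onto it.

As in Thurston's construction \cite{thu76}, take a closed $2$-form on $M$ that is
positive on the fibres and an area form on $B$. The sum of their pull backs is
symplectic on $Y$. The fibres are symplectic, so $c_1(Y)|_M$ is the Euler class of
$\ker Tp$.

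Over $B_0$ the manifold $Y$ is the symplectic product $F\times B_0$. Let $T$ be the
product of non-separating simple closed curves in $F$ and in $B_0$. This torus is
Lagrangian. It is non-zero in real homology, as it meets the product of dual curves
once. By \cite[Lemma 1.6]{gom95} it is symplectic after a small perturbation of the
symplectic form. The retraction maps $T$ to a circle, so all classes pulled back from
$M$ vanish on $T$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:infinite}\label{subsec:pfinfinite}}

(a) By Agol \cite{ago13} and Przytycki--Wise \cite{pw18} the group $\pi_1M$ is
virtually special. So by Agol's fibring theorem \cite[Theorem 5.1]{ago08} there is a
finite cover $M_1$ of $M$ on which the pull back $\phi_1$ of $\phi$ lies in the closed
cone over a fibred face of the Thurston norm ball. The norm of $\phi_1$ is positive,
because the norm is multiplicative under coverings \cite[Corollary 6.13]{gab83}. On
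the closed cone the norm is given, up to sign, by the pairing with the Euler class of
the tangent bundle along the fibres \cite{thu86}. Thus $\phi_1(\kappa)\neq0$ for the
host of $M_1$ from Lemma \ref{lem:fibred}. Proposition \ref{prop:host} gives a closed
characteristic on which $\phi_1$ is non-zero, and we project it to $M$. On a
hyperbolic manifold all non-zero classes have positive norm, which gives the second
statement.

(b) Suppose that such loops $\gamma_1,\ldots,\gamma_m$ exist. Then the same is true in
every finite cover of $M$. Choose a closed oriented hyperbolic $3$-manifold $L$ with
an epimorphism from $\pi_1L$ onto the free group $F_2$, see \cite{ago13}. Sun
\cite[Theorem 1.2]{sun23} proved that a closed oriented $3$-manifold with a hyperbolic
piece has a finite cover that maps with degree one onto any given closed oriented
$3$-manifold. So we may assume that there is a map $f\co M\to L$ of degree one. It
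induces an epimorphism $\pi_1M\to F_2$. Let $w_i$ be the image of $\gamma_i$.

By residual finiteness there is a normal subgroup $H\subset F_2$ of finite index $d$
such that each $w_i\neq1$ has order $o_i\geq m$ in $F_2/H$. The conjugates of
$w_i^{o_i}$ in $F_2$ fall into at most $d/o_i$ conjugacy classes of $H$. Hence all
conjugates of powers of $w_1,\ldots,w_m$ that lie in $H$ span a subspace of
$H_1(H;\Q)$ of dimension at most $d$. But $H$ is free of rank $d+1$. So some non-zero
homomorphism $H\to\Z$ vanishes on all these elements.

Let $f_H\co M_H\to L_H$ be the lift of $f$ to the covers defined by $H$. It has degree
one. The homomorphism defines a class $0\neq\psi\in H^1(L_H;\Z)$ such that $f_H^*\psi$
vanishes on all closed characteristics of $M_H$. By (a) the class $f_H^*\psi$ has
Thurston norm zero, so it is dual to a union of spheres and tori. The image of this
union under $f_H$ is dual to $\psi$. However, every map from a sphere or a torus to a
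closed hyperbolic manifold factors up to homotopy through a circle. Hence $\psi=0$,
which is a contradiction.
\hfill Q.E.D.

\subsection{Graph manifolds\label{subsec:graph}}

A graph manifold need not be virtually fibred. We use a different host, for which
$\kappa$ may be a torsion class. An embedded torus in $M$ is {\bf incompressible} if
it is $\pi_1$-injective.

\begin{prop}
\label{prop:graph}
A closed orientable aspherical graph manifold with non-amenable fundamental group has
a finite cover $M$ with a host such that $\kappa\neq0$ and every class in $H^2(M;\R)$
that vanishes on all incompressible tori extends.
\end{prop}

\begin{proof}
{\it A plumbing.} If the manifold is geometric, it is finitely covered by an oriented
circle bundle over a surface of genus at least $2$. Otherwise we use Kapovich--Leeb
\cite[Lemma 2.1]{kl98}. They provide a finite cover whose Seifert pieces are products
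$\Sigma_v^\circ\times S^1$, with $\Sigma_v^\circ$ orientable of genus at least $2$,
such that the fibres of adjacent pieces have intersection number $\pm1$. In both cases
the cover is the boundary of a plumbing $P$ of disc bundles over closed oriented
surfaces $\Sigma_v$ of genus at least $2$, cf.\ \cite{neu81}. The plumbing is
determined by a connected graph, signs of the edges, Euler numbers $b_v$, and the
genera.

After passing to a double cover if necessary, the graph is bipartite and so has no
loops. Choose a homomorphism $H_1(P;\Z)\to\Z/3$ that is non-zero on each
$H_1(\Sigma_v;\Z)$, and replace $P$ by the associated cover. This is a plumbing with
the same vertices, in which all edges and Euler numbers are tripled. So the
intersection form of $P$ is now divisible by $3$.

{\it Raising the genera.} We claim that $\partial P$ is finitely covered by the
boundaries of plumbings with the same graph, signs and Euler numbers, in which all
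genera are arbitrarily large. Let $m$ be odd. For a circle bundle, pull back to a
connected $m$-fold cover of the base and take an $m$-th root of the resulting bundle.

If the graph has edges, define a homomorphism from $\pi_1\Sigma_v^\circ$ to the
symmetric group on $m$ letters as follows. Send each boundary generator to an
$m$-cycle. The product of these cycles is an even permutation, and hence a commutator.
Use the generators of one handle to satisfy the relation, and send the other
generators to the identity. We obtain a connected $m$-fold cover of $\Sigma_v^\circ$
in which each boundary circle has connected preimage. Take its product with the
$m$-fold cover of $S^1$. On each boundary torus this covering is multiplication by $m$
on $\R^2/\Z^2$, which commutes with the linear gluing maps. So the covers of the pieces
can be glued by the same matrices as before. The Euler characteristic of
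$\Sigma_v^\circ$ is multiplied by $m$, while the number of boundary circles is
unchanged. This proves the claim.

{\it The embedding.} Let $B$ be a closed oriented surface of large genus. Each handle
of $B$ gives a pair of product tori in $T^2\times B$ that have self-intersection zero
and meet transversely in one point. Different pairs are disjoint, and all are disjoint
from a symplectic torus $T=T^2\times\{*\}$. Let $Y$ be a symplectic blow-up of
$T^2\times B$ at many points away from all these tori.

For each edge take one pair, orient it according to the sign of the edge, and assign
one of its tori to each of the two vertices. Resolving the intersection point of a
further, positively intersecting pair gives a surface of self-intersection $2$. Write
$b_v=2p_v-q_v$ with $p_v\geq0$ and $q_v\geq1$. Assign $p_v$ such surfaces and $q_v$
oriented exceptional spheres to the vertex $v$, using no surface twice. Join all
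surfaces assigned to $v$ by tubes, respecting orientations. This gives connected
surfaces $\Sigma_v\subset Y\setminus T$ whose self-intersections and signed
intersection points are those of the plumbing.

Reversing the orientation of one exceptional sphere changes
$\langle c_1(Y),[\Sigma_v]\rangle$ by $\pm2$ and preserves the intersection data. So we
may assume that this number is not divisible by $3$ for some $v$. By adding trivial
handles we make the genera equal to those of one of the plumbings from the previous
step. From now on $P$ denotes this plumbing, realized as a regular neighbourhood of
$\bigcup\Sigma_v$ in $Y\setminus T$, and $M=\partial P$.

{\it The class $\kappa$.} If $\kappa=0$, then $c_1(Y)|_P$ comes from
$H^2(P,M;\Z)\cong H_2(P;\Z)$. Its values on the $\Sigma_v$ are then values of the
intersection form, and so they are divisible by $3$. Hence $\kappa\neq0$.

{\it Extension.} We use real coefficients. The kernel of $H_2M\to H_2P$ is dual to the
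image of $H^1P\to H^1M$. It is therefore spanned by the gluing tori and by the
vertical tori over non-separating simple closed curves in the base surfaces. All these
tori are incompressible. The classes $[\Sigma_v]$ and $[T]$ are linearly independent
in $H_2Y$, as one sees by intersecting with the exceptional spheres. So the same tori
span the kernel of $H_2M\to H_2Y/\R[T]$. A class that vanishes on this kernel extends.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}\label{subsec:pfmain}}

Suppose that $(M,\omega)$ has no closed characteristic. The same then holds for all
covers, and we may assume that $M$ is connected and orientable. By Taubes \cite{tau07}
the virtually contact manifold and all its finite covers are non-trivial. So $\pi_1M$
is non-amenable by Lemma \ref{lem:average}.

Bae--Wiegand--Zehmisch \cite[Theorem 1.1]{bwz} proved that a closed non-trivial
virtually contact $3$-manifold with a $C^3$-bounded contact form on $\widetilde M$ has
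a closed characteristic if $\pi_2\widetilde M\neq0$ or if the contact structure is
overtwisted. This applies to the lift of any of the forms $\alpha_G$ from Lemma
\ref{lem:average}. We conclude that $\pi_2M=0$, so that $M$ is aspherical. Since
overtwisted discs lift, we also conclude that each $\ker\alpha_G$ is tight.

By Theorem \ref{thm:infinite}(b) the manifold $M$ is a graph manifold. Replace it by
the finite cover from Proposition \ref{prop:graph}. Let $F\subset M$ be an
incompressible torus and $G=\pi_1F\cong\Z^2$. Then $F$ lifts to an embedded torus in
$\widetilde M/G$. There $\omega=\rmd\alpha_G$, so $[\omega]$ vanishes on $F$. By
Eliashberg's inequality \cite[Theorem 2.2.1]{eli92} the Euler class of the tight
contact structure $\ker\alpha_G$ vanishes on embedded tori. As $\ker\alpha_G$ is
transverse to $\ker\omega$, this says that $e_\omega$ vanishes on $F$.

Hence $[\omega]$ and $e_\omega$ extend. Since $\kappa\neq0$, Proposition
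\ref{prop:host} applies with $\phi$ the identity of $H_1(M;\Z)$. It gives a closed
characteristic, contrary to our assumption.
\hfill Q.E.D.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
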